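\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newcommand{\diff}{\operatorname{Diff}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\diam}{\operatorname{diam}}
\def\cD{\mathcal{D}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\cU{\mathcal{U}}
\def\cV{\mathcal{V}}
\def\cW{\mathcal{W}}
\def\EE{\mathbb{E}}
\def\PP{\mathbb{P}}
\newtheorem{ttt}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{coro}[lem]{Corollary}
\newtheorem{que}{Question}

\begin{document}
\title{Density of robust transitivity among conservative diffeomorphisms with a dominated splitting}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every conservative diffeomorphism with a dominated splitting is $C^1$ approximated by conservative diffeomorphisms all of whose $C^1$ perturbations, conservative or not, are topologically mixing. No hyperbolic subbundle is assumed. Moreover, for all these perturbations Lebesgue almost every orbit is non-uniformly hyperbolic. This proves, in a stronger form, the conjecture of Dolgopyat and Wilkinson \cite{DW} on stable transitivity.
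\end{abstract}

\section{Introduction}

A dynamical system is transitive if it has a dense forward orbit. The following questions about this property have been studied for a long time:
\begin{enumerate}
\item Which systems remain transitive after any small perturbation?
\item Can they be recognized from the action of their derivative?
\end{enumerate}

Let $M$ be a closed connected manifold of dimension $d$ with a smooth probability volume $m$. Diffeomorphisms preserving $m$ are called conservative, and form the space $\diff^1_m(M)$. We say that $f$ is \emph{robustly transitive} if it has a neighborhood in $\diff^1(M)$ made of transitive maps. A conservative $f$ is \emph{stably transitive} if it has such a neighborhood in $\diff^1_m(M)$.

The first non-hyperbolic robustly transitive examples, by Shub \cite{Sh}, Ma\~n\'e \cite{Ma} and Bonatti--D\'iaz \cite{BD}, are partially hyperbolic. Later, Bonatti--Viana \cite{BV} and Tahzibi \cite{T} gave examples without any hyperbolic subbundle. All of them have a \emph{dominated splitting}: a continuous invariant decomposition $TM=E\oplus F$ into non-zero bundles such that, for some $l\ge1$,
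$$\|Df^l|E_x\|\,\|(Df^l|F_x)^{-1}\|<1\quad\text{for all } x\in M.$$
Such a splitting is necessary for robust transitivity, by Bonatti--D\'iaz--Pujals \cite{BDP}, and also for stable transitivity (see \cite{BDP,AM}). Dolgopyat and Wilkinson \cite[Conjecture 0.3]{DW} conjectured a converse: in $\diff^1_m(M)$, the stably transitive diffeomorphisms and those with a dominated splitting have the same closure.

They proved the density of stable transitivity for partially hyperbolic splittings $E^s\oplus E^c\oplus E^u$, by means of accessibility. That argument needs both strong foliations, and says nothing about non-conservative perturbations. Recently Crovisier and Potrie \cite[Theorem B]{CP} obtained the density of robust transitivity among conservative partially hyperbolic diffeomorphisms with $\dim E^c=1$. Without any splitting, transitivity \cite{BC} and topological mixing \cite{AC} hold on a residual subset of $\diff^1_m(M)$.

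In this paper we treat all dominated splittings and all perturbations.

\begin{ttt}\label{main}
There is an open set $\cO\subset\diff^1(M)$ with the following properties. Every conservative diffeomorphism with a dominated splitting lies in the closure of $\cO\cap\diff^1_m(M)$. Every $g\in\cO$ is topologically mixing, and has a hyperbolic periodic point whose stable and unstable manifolds are dense and whose homoclinic class is $M$.
\end{ttt}

\begin{coro}
The stably transitive diffeomorphisms, the robustly transitive ones and those with a dominated splitting have the same closure in $\diff^1_m(M)$. Topological mixing holds on an open and dense subset of each of these classes.
\end{coro}

The first assertion contains the conjecture. The second answers the conservative case of Question 2 of Abdenur and Crovisier \cite{AC}. Theorem~\ref{main} is deduced from a statement on typical orbits.

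\begin{ttt}\label{nuh}
The set $\cO$ can be chosen so that each $g\in\cO$ has a dominated splitting $E_g\oplus F_g$ with the following property. For some Riemannian metric, some $K,\gamma>0$ and all $N\geq1$, the inequalities
$$\sum_{j=0}^{N-1}\log\|Dg|E_g(g^jx)\|\le-\gamma N,\qquad
\sum_{j=0}^{N-1}\log\|(Dg|F_g(g^jx))^{-1}\|\le-\gamma N$$
hold outside a set of volume at most $Ke^{-\gamma N}$.
\end{ttt}

Let us make two comments on the statements.
\begin{enumerate}
\item A perturbation is needed: the product of an Anosov map with the identity has a dominated splitting and is not transitive.
\item The maps in $\cO$ are only $C^1$ and need not preserve a volume, so the Hopf argument does not apply to them. In fact stable ergodicity does not imply robust transitivity, as Shi's examples \cite{Shi} show.
\end{enumerate}

Our starting point is the mechanism of \cite[Sections 5 and 6]{T}, which builds on \cite{BV,ABV}. Since volume is expanded along $F$, the points of a center-unstable disk with a given itinerary have exponentially small measure. Counting itineraries then gives non-uniform hyperbolicity, so that small disks grow and meet the stable manifold of a periodic point. In \cite{T} the bad itineraries are few because the map is hyperbolic outside a small region. Here there is no such region. We use the same volume estimate to show that randomly perturbed orbits rarely revisit a small box. This allows one diffeomorphism to imitate independent noise, on all large disks at once.

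Several other ideas are borrowed. Choosing a perturbation at random, with a failure probability small enough to cover all configurations, comes from Moreira--Yoccoz \cite{MY}, and was used for blenders in \cite{ACW2}. The relation between fast mixing with noise and the absence of regular eigenfunctions is from \cite{CKRZ}. The passage through many scales in Section~\ref{poincare} is in the spirit of \cite{AV}, and each step uses a quadrilateral like those of \cite{DW}. Nearly periodic points are treated by induction on the period, as in \cite{KH}.

Section~\ref{prelim} contains definitions and known tools. In Section~\ref{density} we prove the theorems assuming two propositions. The second proposition is deduced from the first in Section~\ref{nonuniform}. The first is proved in Section~\ref{random}, using a Poincar\'e inequality which occupies Section~\ref{poincare} and the Appendix.

\section{Preliminary}\label{prelim}

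If a conservative map has a dominated splitting $E\oplus F$, its Jacobians along $E$ and $F$ are reciprocal up to a bounded factor. By domination, volume grows exponentially along $F$. For $d=2$ the map is therefore Anosov, and both theorems are classical. From now on $d\geq 3$.

\medskip\noindent{\bf Generic properties}: We use the following results.
\begin{itemize}
\item For generic $f\in\diff^1_m(M)$, either all Lyapunov exponents vanish almost everywhere, or $f$ is ergodic and has a dominated splitting $E\oplus F$ with negative exponents on $E$ and positive exponents on $F$ \cite[Theorem B]{ACW1}.
\item For generic $f\in\diff^1_m(M)$ and any hyperbolic periodic points $p,q$ of the same index, $W^u(p)$ and $W^s(q)$ have a transverse intersection \cite[Theorems 3 and 4]{AC}.
\item Smooth diffeomorphisms are dense in $\diff^1_m(M)$ \cite{Av}.
\end{itemize}
Fix a generic $f_0$ with a dominated splitting. Its exponents do not all vanish, so let $E\oplus F$ be the splitting of the first item. It is enough to find, in any neighborhood of $f_0$, an open subset of $\diff^1(M)$ which contains a conservative map and on which the conclusions of both theorems hold.

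\begin{lem}\label{metric}
There are $\chi>0$ and a smooth metric, with $E$ and $F$ nearly orthogonal, such that the functions
$$a=-\log\|(Df_0|F)^{-1}\|,\quad b=\log\|Df_0|E\|,\quad \varphi=(4\chi-a)^++(4\chi+b)^+$$
satisfy $a-b>8\chi$ and $\int\varphi\,dm<\chi/100$.
\end{lem}
\begin{proof}
Start with any metric. By domination and Kingman's theorem, for small $\chi$ and large $l=2^k$ the inequalities hold for $a_l=-\frac1l\log\|(Df_0^l|F)^{-1}\|$ and $b_l=\frac1l\log\|Df_0^l|E\|$. We now average as in \cite{Bo}. The geometric mean $p\#q$ of two inner products is symmetric, monotone, equivariant, and homogeneous of degree $1/2$ in each variable. So if $(G^2)^*p\ge\lambda^2p$ at a point, then $q=p\#G^*p$ satisfies $G^*q\ge\lambda q$ there, and likewise for upper bounds. Apply this with $G=f_0^{l/2},f_0^{l/4},\dots,f_0$, on $F$ and on $E$. We get continuous metrics with $a\ge a_l$ and $b\le b_l$. Take their orthogonal sum and smooth it.
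\end{proof}

\noindent{\bf Disks and hyperbolic times}: Let $\Lambda\geq 2$ be twice a common Lipschitz constant for all maps near $f_0$ and their inverses. Fix a small $\epsilon>0$, to be chosen in Section~\ref{nonuniform} in terms of $f_0$. Then take $\rho>0$ and a neighborhood $\cU$ of $f_0$ in $\diff^1(M)$, both very small in terms of $\epsilon$. In exponential charts of size $20\Lambda\rho$, the derivative of any $g\in\cU$ is then $\epsilon^2$-close to the block diagonal map $Df_0$. Also $a$ and $b$ vary by less than $\chi/2$ on these charts, and $g^{\pm1}$ is $\rho$-close to $f_0^{\pm1}$.

An \emph{$F$-graph} is the image by some $\exp_x$ of an $\epsilon$-Lipschitz graph over a subset of $F_x$, with values in $E_x$, contained in the ball of radius $10\rho$. If the graph passes through $0$ and its domain is the ball of radius $t$, we call it an \emph{$F$-disk} of radius $t$ centered at $x$. We define $E$-disks likewise, and write $\Leb$ for the volume of dimension $u=\dim F$.

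By the graph transform, the image under $g\in\cU$ of an $F$-disk of radius $t\le5\rho$ at $x$ contains an $F$-disk of radius $\min(5\rho,e^{a(x)-\chi}t)$ at $gx$. Its Lipschitz constant is at most $e^{-\chi}\epsilon$, so it also contains $F$-disks centered at its other interior points.

Write $S_k\psi=\sum_{j<k}\psi\circ g^j$. Following \cite{ABV}, we call $k$ a \emph{hyperbolic time} of $x$ if $S_k(a-2\chi)(x)\ge S_j(a-2\chi)(x)$ for all $0\le j\le k$.

\begin{lem}\label{hyp}
Let $k$ be a hyperbolic time of $x$ for $g\in\cU$, let $t\le5\rho$, and put
$$t_j=t\exp\big(-S_{k-j}(a-\chi)(g^jx)\big)\le te^{-\chi(k-j)}.$$
If $D$ is an $F$-disk of radius at least $t_0$ at $x$, then $g^kD$ contains an $F$-disk $D_k(x,t)$ of radius $t$ at $g^kx$ whose preimage at time $j$ lies in an $F$-disk of radius $t_j$ at $g^jx$. Different choices of $D$ give graphs at distance $O(e^{-\chi k})$.
\end{lem}
\begin{proof}
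Iterate the graph transform. For the last assertion, take a point on each graph, with the same $F$-coordinate. The differences between their preimages stay in the cone around $E$, and at time $0$ they are $O(t_0)$ apart. So their distance is $O(t_0e^{S_k(b+\chi)(x)})=O(e^{-6\chi k})$.
\end{proof}

We call $D_k(x,2\rho)$ a \emph{disk of age $k$}. It is also a disk of any smaller age.

\medskip\noindent{\bf Key property: the volume of an itinerary}. The next lemma is a local form of the estimate in \cite[Section 6]{T}. Below, $C$ and $c$ are positive constants which may change from line to line.

\begin{lem}\label{key}
There are $c_0,\rho_0>0$, depending only on $f_0$, with the following property. Let $G_j=g_j\circ\dots\circ g_1$ with all $g_i\in\cU$. If $A$ is a Borel subset of an $F$-graph and $\diam G_jA\le\rho_0$ for $0\le j\le k$, then
$$\Leb(A)\le Ce^{-c_0k}(\diam G_kA)^u.$$
Consequently, if $R\ge1$ and $2\Lambda^ks\le\rho_0$, with $s$ small, then
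\begin{equation}\label{ball}
m\big(B(x,s)\cap G_k^{-1}B(y,Rs)\big)\le CR^de^{-c_0k}s^d .
\end{equation}
\end{lem}
\begin{proof}
Fix a thin cone field around $F$, independent of $\epsilon$. It is strictly invariant, and $G_k$ expands the volume of the $u$-planes in it by at least $C^{-1}e^{c_0k}$. For $\rho_0$ small, the chord between two points of $G_jA$ stays in the cone for all $j\le k$. Hence $G_kA$ is a Lipschitz graph, of volume at most $C(\diam G_kA)^u$. For (\ref{ball}), foliate $B(x,s)$ by flat disks parallel to $F_x$.
\end{proof}

\noindent{\bf Periodic points}: Large disks will be caught by the following set.

\begin{lem}\label{per}
After reducing $\cU$, there are a finite union $P$ of hyperbolic periodic orbits of $f_0$, with unstable space $F$, and an open set $O$ with $m(O)>0.99$, such that for all $g\in\cU$:
\begin{itemize}
\item every $F$-disk (resp.\ $E$-disk) of radius $\rho$ centered in $O$ meets $W^s_{loc}(P_g)$ (resp.\ $W^u_{loc}(P_g)$), where $P_g$ is the continuation of $P$;
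\item $W^u(p)$ and $W^s(q)$ have a transverse intersection for all $p,q\in P_g$.
\end{itemize}
\end{lem}
\begin{proof}
Consider the set of $x$ such that, for all $k\ge1$,
$$\sum_{0\le j<k}b(f_0^jx)\le-\chi k,\qquad \sum_{1\le j\le k}a(f_0^{-j}x)\ge\chi k.$$
By the maximal ergodic theorem applied to $\varphi$, its measure is at least $1-2/300$. Almost every point of this set returns to it arbitrarily close to itself. The Liao--Gan lemma \cite{Gan} says that an orbit segment which satisfies the first inequalities from its beginning and the second ones from its end, and whose endpoints are $\delta$-close, is $C\delta$-shadowed by a periodic orbit. So almost every point of the set is a limit of periodic points satisfying the same inequalities with $\chi/2$. Their local invariant manifolds are tangent to $E$ and $F$ and have uniform size. Let $O$ be a union of balls of a small fixed radius around finitely many of them. The second item is a generic property, and both items are open.
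\end{proof}

Fix a continuous $\zeta:M\to[0,1]$ supported in $O$ with $\int\zeta\,dm>0.99$, and put
$$\phi=\varphi+\chi(1-\zeta)-\chi/10,\qquad\text{so that}\quad \int\phi\,dm<0 .$$
The whole setting is symmetric. For $f_0^{-1}$ one exchanges $E$ and $F$, and replaces $a,b$ by $-b\circ f_0^{-1},-a\circ f_0^{-1}$.

\section{Density of the invariant manifolds}\label{density}

The main perturbation result says that, on every old disk, nearly all points behave like typical points of the volume for a certain time.

\begin{pro}\label{typical}
There is $\beta>0$, depending only on $f_0$, with the following property. Let $\cW\subset\cU$ be an open set containing a conservative map, and let $\kappa>0$. There are arbitrarily small $r>0$, with arbitrarily large $n\le r^{-\kappa}$, and a smooth conservative $g_*\in\cW$ with $\|g_*\|_{C^2}\le r^{-2}$, such that
\begin{equation}\label{most}
\Leb\{y\in D: S_n\phi(y)\ge0\}\le r^\beta
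\end{equation}
for every $g$ close enough to $g_*$ in $\diff^1(M)$ and every disk $D$ of age $n^2$ for $g$.
\end{pro}

\begin{pro}\label{tail}
Suppose that $\epsilon$ and $\kappa$ are small in terms of $f_0$, and that $r$ and $1/n$ are small. Then there are $K,\gamma>0$ and a neighborhood of $g_*$ in $\diff^1(M)$ on which
$$m\{S_Nb\ge-3\chi N\}\le Ke^{-\gamma N}\quad\text{for all }N\ge1.$$
\end{pro}

\noindent{\bf Proof of Theorems \ref{main} and \ref{nuh}.}
Apply the two propositions, and then apply them to the inverse maps inside the open set just obtained. We get an open set $\cV\subset\cU$, containing a conservative map, where their conclusions hold for both $g$ and $g^{-1}$, with common $K,\gamma$. Reduce $\cV$ so that the Jacobian of each $g\in\cV$ with respect to $m$ lies between $e^{-\gamma/2}$ and $e^{\gamma/2}$. Fix $g\in\cV$.

If $S_Na(x)\le\frac52\chi N$, then $g^Nx$ belongs to the exceptional set of Proposition~\ref{tail} for $g^{-1}$. Changing variables gives
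$$m\{S_Na\le\tfrac52\chi N\}\le Ke^{-\gamma N/2}.$$
Since $\log\|Dg|E_g\|\le b+\chi$ and $\log\|(Dg|F_g)^{-1}\|\le-a+\chi$, Theorem~\ref{nuh} follows. By the Borel--Cantelli lemma, almost every $x$ has infinitely many hyperbolic times and satisfies
\begin{equation}\label{contr}
\sup_j S_j(b+3\chi)(x)<\infty .
\end{equation}

Take such an $x$, any small $F$-disk $D$ centered at $x$, and a large hyperbolic time $k$. By (\ref{most}) there is $y\in D_k(x,\rho)$ with $S_n\phi(y)<0$. Then $S_n\varphi(y)<\chi n/10$, and $g^jy\in O$ for at least nine tenths of the times $j<n$.

Let $(v,w]$ be a maximal run of non-hyperbolic times of $y$ in $[1,n]$. The mean of $a$ over $[v,w)$ is less than $2\chi$, so that of $\varphi$ exceeds $2\chi$. Hence these runs have total length at most $n/20$, and $y$ has a hyperbolic time $j\in[n/2,n)$ with $g^jy\in O$. By Lemmas~\ref{hyp} and \ref{per}, there is $x'\in D$ with
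$$g^kx'\in D_k(x,2\rho),\qquad g^{k+j}x'\in W^s_{loc}(P_g).$$
So $W^s(P_g)$ is dense, and by symmetry so is $W^u(P_g)$. By Lemma~\ref{per} and the $\lambda$-lemma, $W^s(p)$ and $W^u(p)$ are dense for each point $p\in P_g$.

Given non-empty open sets $U,U'$, the first meets $W^s(p)$ and the second meets $W^u(g^ip)$ for every $i$. By the $\lambda$-lemma, $g^NU$ meets $U'$ for all large $N$. Thus $g$ is topologically mixing.

Finally, $g^kx'$ is the center of an $E$-disk in $W^s(P_g)$ whose radius $r_0$ does not depend on $k$. Pulling it back, we find such a disk centered at $x'$, of radius at least $r_0\min_{i\le k}e^{-S_i(b+2\chi)(x)}$. By (\ref{contr}) this is bounded below, while $x'\to x$ as $k\to\infty$. The same holds for $W^u(P_g)$ and $F$-disks. Therefore almost every $x$ is a limit of transverse intersections of $W^s(P_g)$ and $W^u(P_g)$, and the homoclinic class of $p$ is $M$. \qed

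\medskip
The exchange between $g$ and $g^{-1}$ used that the Jacobian is close to one. So our method leaves open the general form of the problem discussed in \cite{CP}.

\begin{que}
Is every $C^1$-generic transitive diffeomorphism robustly transitive?
\end{que}

\section{Non-uniform hyperbolicity}\label{nonuniform}

Here we deduce Proposition~\ref{tail} from Proposition~\ref{typical} by counting itineraries. Let $g$ be $\eta$-close to $g_*$ in the $C^1$ topology. The constants $C$ do not depend on $r$, $n$ or $\eta$, and $C_0$ depends only on $f_0$.

\begin{lem}\label{dist}
In Lemma~\ref{hyp}, let $D$ be of class $C^1$. On the preimage of $D_k(x,t)$, the Jacobian of $g^k|D$ varies by a factor of at most $Cr^{-C_0\epsilon}e^{C\eta k}$.
\end{lem}
\begin{proof}
Take two points of the preimage. At time $j$ their distance is $d_j\le Ce^{-\chi(k-j)}$. Let $\alpha_j$ be the distance between the slopes of their tangent spaces. By domination,
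$$\alpha_{j+1}\le e^{-\chi}\alpha_j+C(r^{-2}d_j+\eta).$$
The logarithms of the two Jacobians at step $j$ differ by at most $C(\alpha_j+r^{-2}d_j+\eta)$. The sum of these terms over $j\le k-2\chi^{-1}\log(1/r)$ is at most $C+C\eta k$. At each remaining step both logarithms are within $O(\epsilon)$ of $\log|\det Df_0|F(g^jx)|$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{tail}]
By Fubini's theorem it is enough to work on a flat disk $D$ parallel to $F$ in a chart, with points at distance at least $\rho$ from its boundary, and with $N$ large. For such a point $x$, let $t_0$ be its first hyperbolic time $\ge n^2$, and $t_{i+1}$ its first hyperbolic time $\ge t_i+n$. Let $t_0<\dots<t_q$ be those smaller than $N$. Put
$$I=\{i<q: S_n\phi(g^{t_i}x)\ge\chi n/10\}.$$
The data $(t_0,\dots,t_q;I)$ form the itinerary of $x$.

We first show that $I$ is large for exceptional points. Cut $[0,N)$ at the times $t_i$. In a piece $[t_i,w)$, let $v$ be the last hyperbolic time, so that $v<t_i+n$. The mean of $a$ over $[v,w-1)$ is at most $2\chi$. As $b<a-8\chi$, the sum of $b+4\chi$ over $[v,w)$ is at most $C_0$. Its sum over $[t_i,v)$ is at most $S_n\varphi(g^{t_i}x)$. This is always at most $C_0n$, and it is at most $\chi n/5$ if $i<q$ and $i\notin I$. In the same way, the initial piece contributes $O(n^2)$. Altogether,
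$$S_Nb(x)+4\chi N\le\Big(\frac\chi5+\frac{C_0}n\Big)N+C_0n\,\#I+Cn^2 .$$
So $S_Nb(x)\ge-3\chi N$ implies $\#I\ge\theta N/n$, where $\theta=\chi/(2C_0)$.

Now let $A\subset D$ be the set of points with a given itinerary, and put
$$p_i=\sup_{x\in A}\Leb\big(g^{t_i}A\cap D_{t_i}(x,\rho)\big).$$
Fix $x\in A$. Among the $y\in A$ with $g^{t_i}y\in D_{t_i}(x,\rho)$, choose a maximal family for which the disks $D_{t_{i+1}}(y,\rho/4)$ are disjoint. The corresponding disks of radius $\rho$ cover the images of all these $y$. The preimages at time $t_i$ of the disjoint disks lie in $D_{t_i}(x,2\rho)$, which has age $n^2$. If $i\in I$, they also lie in $\{S_n\phi\ge0\}$, because $S_n\phi$ varies by $o(n)$ on each of them. By Lemma~\ref{dist} and (\ref{most}),
$$p_i\le Cr^{-C_0\epsilon}e^{C\eta(t_{i+1}-t_i)}p_{i+1},$$
with an additional factor $r^\beta$ when $i\in I$. The same argument gives $\Leb(A)\le Cr^{-C_0\epsilon}e^{C\eta t_0}p_0$, and $p_q\le C$.

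An interval of length $n$ contains at most one $t_i$, so there are at most $(2n+1)^{N/n+1}$ itineraries. The exceptional set therefore has measure at most
$$e^{C\eta N}\big(Cr^{-\kappa-C_0\epsilon}\big)^{N/n+1}\,r^{\beta\theta N/n}.$$
Choose $\epsilon$ and $\kappa$ with $\kappa+C_0\epsilon<\beta\theta/2$, then $r$ small, and finally $\eta$ much smaller than $1/n$. The bound then decays exponentially in $N$.
\end{proof}

\section{Random perturbations}\label{random}

In this section we prove Proposition~\ref{typical}. Functions are complex valued and $\|\cdot\|$ is the norm of $L^2(m)$. We measure oscillation at scale $s$ by
$$[\psi]_{s,A}^2=s^{-d}\int_A\int_{B(x,s)}|\psi(x)-\psi(y)|^2\,dm(y)\,dm(x),\qquad [\psi]_s=[\psi]_{s,M}.$$
We will need the following inequality, proved in Section~\ref{poincare}.

\begin{pro}\label{PI}
Let $f'\in\cU$ be smooth and conservative, and let $\kappa>0$. There are a smooth conservative $f$ arbitrarily $C^1$ close to $f'$ and an arbitrarily small $r>0$ such that $\|f\|_{C^2}\le1/r$ and
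$$\|\psi\|\le r^{-\kappa}\big(\|\psi\circ f-z\psi\|+[\psi]_r\big)$$
for all $\psi\in L^2(m)$ of mean zero and all $z\in\mathbb C$ with $|z|=1$.
\end{pro}

\subsection{Some general facts}

\begin{lem}\label{osc}
Let $R\ge1$, with $Rs$ small, and let $A$ contain the $10Rs$-neighborhood of $A'$.
\begin{enumerate}
\item[(a)] If $\Phi:A'\to M$ is injective, preserves volume and moves points by at most $Rs$, then $\|\psi\circ\Phi-\psi\|_{L^2(A')}\le CR^C[\psi]_{s,A}$. The same bound holds for $[\psi]_{t,A'}$ when $t\le Rs$.
\item[(b)] If $\psi$ has mean zero, then $\psi=\psi'+\psi''$ with $\|\psi'\|_{L^{2d/(d-2)}}\le Cs^{-1}[\psi]_s$ and $\|\psi''\|\le C[\psi]_s$. In particular $\|\psi\|\le Cs^{-1}[\psi]_s$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $B$ be a ball of radius $2Rs$ and $\psi_B$ the mean of $\psi$ on $B$. Comparing means along chains of $O(R)$ overlapping balls of radius $s/4$ gives $\int_B|\psi-\psi_B|^2\le CR^C[\psi]^2_{s,2B}$. Summing over a cover of $A'$ with bounded overlap gives (a). For (b), glue the local means of $\psi$ with a partition of unity at scale $s$, and subtract the integral. This gives $\psi'$ with $s\|\nabla\psi'\|+\|\psi-\psi'\|\le C[\psi]_s$. Now use Sobolev's inequality.
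\end{proof}

We next define a random conservative diffeomorphism. Fix a finite atlas of volume preserving charts. Let $s:M\to(0,\infty)$ be a small function with small Lipschitz constant, called the \emph{size}, and let $\tau>0$ be a small number, called the \emph{strength}.

Take a maximal family of disjoint balls $B(x_\alpha,s_\alpha/3)$, where $s_\alpha=s(x_\alpha)$. The balls $B(x_\alpha,s_\alpha)$ cover $M$. Choose divergence free fields $X_{\alpha,1},\dots,X_{\alpha,d}$ supported in $B(x_\alpha,C_1s_\alpha)$, with $\|D^jX_{\alpha,i}\|\le Cs_\alpha^{1-j}$ for $j\le2$, and with $X_{\alpha,i}=s_\alpha\partial_i$ on a coordinate cube containing $B(x_\alpha,3s_\alpha)$.

Divide the indices $\alpha$ into a bounded number of classes, so that the supporting balls in each class are disjoint. Let $\omega_{\alpha,i}$ be independent and uniform in $[-\tau,\tau]$. For each class and each $i$, the time-$\omega_{\alpha,i}$ maps of the fields $X_{\alpha,i}$ form a \emph{layer}. Let $h=h_\omega$ be the composition of all layers, the $d$ layers of each class being consecutive. We say that $x$ \emph{sees} $\omega_{\alpha,i}$ if $d(x,x_\alpha)\le2C_1s_\alpha$.

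\begin{lem}\label{noise}
The map $h$ has the following properties.
\begin{enumerate}
\item[(a)] It is $C\tau$-close to the identity in $C^1$, $d(hx,x)\le s(x)$, and $\|h\|_{C^2}\le C/\min s$.
\item[(b)] The point $h(x)$ depends only on the variables that $x$ sees. Its law has density at most $C(\tau s(x))^{-d}$.
\item[(c)] If $h'$ is an independent copy of $h$, then
$$\EE\|\psi\circ h-\psi\|^2+[\psi]^2_{\min s}\le C_\tau\,\EE\|\psi\circ h-\psi\circ h'\|^2 .$$
\end{enumerate}
\end{lem}
\begin{proof}
Item (a) and the first part of (b) are immediate. If $x\in B(x_\alpha,s_\alpha)$, the $d$ flows with index $\alpha$ translate the point by a uniform vector in a cube of side $2\tau s_\alpha$. The later layers preserve volume, which gives the density bound.

For (c), let $V$ be the expectation on the right, and write $h=H\circ\tilde h$ with $H$ the last layer. Resampling only $H$ gives a smaller variance, so $\EE\|\psi\circ H-\psi\circ H'\|^2\le V$. This is a sum over the disjoint supports. In each term only the difference of the two flow times matters, and its density is at least half that of one flow time. Hence $\EE\|\psi\circ H-\psi\|^2\le2V$. It follows that the quantity $V$ for $\tilde h$ is at most $CV$, and we can repeat the argument. So $\EE\|\psi\circ H-\psi\|^2\le CV$ for every layer $H$, which bounds the first term.

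On each cube these layers are the coordinate translations of length up to $\tau s_\alpha$. Their mean square increments bound the variance of $\psi$ on the cube, up to a factor $C_\tau$. Summing over the cubes bounds the second term.
\end{proof}

\subsection{Independent noise}

Take a smooth conservative $f'\in\cW$, and let $f,r$ be given by Proposition~\ref{PI} with exponent $\kappa/10$. Fix $\tau$, independent of $r$, so that $f\circ h\in\cW$ for all $h$ of strength $\tau$. Put
$$n_0=\lceil r^{-4\kappa/10}\rceil,\qquad n=n_0^2,\qquad \sigma=r^{1/2}.$$
Let $k_1\le k_2/2$ and $k_2\le k_3/2$ be the integer parts of positive multiples of $\log(1/r)$, with coefficients depending only on $f_0$, such that
$$\Lambda^{k_3}\le r^{-1/100},\qquad \Lambda^{4dk_2}\le e^{c_0k_3},\qquad \Lambda^{4k_1}\le e^{\chi k_2}.$$
We call a quantity \emph{negligible} if it is $O(r^\gamma)$ for some $\gamma>0$ depending only on $f_0$. We may decrease $\kappa$, so the finitely many multiplications by powers of $n$ made below preserve this property.

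The noise has to be finer near periodic points of low period. Define
$$\Delta(x)=\min_{1\le k\le k_1}d(f^kx,x),\qquad s(x)=\min\big\{\sigma,\max\{r,\Lambda^{-2k_1}\Delta(x)\}\big\},$$
and let $Z=\{s<\sigma\}$. The Lipschitz constant of $s$ is at most $2\Lambda^{-k_1}$. Consider the Markov chain
$$X_{j+1}=f(h_j(X_j)),$$
where the $h_j$ are independent, of size $s$ and strength $\tau$.

\begin{lem}\label{mix}
From any starting point, the probability that $\sum_{j<n}\phi(X_j)\ge\frac n2\int\phi\,dm$ is at most $r$.
\end{lem}
\begin{proof}
The operator $\cP\psi=\EE\,\psi\circ f\circ h$ is a contraction on the functions of mean zero. Let $\|\psi\|=|z|=1$ and $\delta=\|\cP\psi-z\psi\|$. Expanding the square gives $\EE\|\psi\circ f\circ h-z\psi\|^2\le2\delta$. Lemma~\ref{noise}(c), applied to $\psi\circ f$, then gives
$$\|\psi\circ f-z\psi\|^2+[\psi\circ f]_r^2\le C\delta,$$
and so $[\psi]^2_r\le C\delta$. By Proposition~\ref{PI}, $\delta\ge1/R$ with $R=r^{-3\kappa/10}$.

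The resolvent of $\cP$ therefore exists for $|z|\ge1-1/(2R)$, with norm at most $2R$ on the boundary circle. Cauchy's formula gives $\|\cP^j\|\le2R(1-1/(2R))^j$. Since $X_1$ has density at most $Cr^{-d}$, the expectation of $\phi(X_{n_0})$ is $\int\phi\,dm+o(1)$, uniformly in $X_0$. Split $[0,n)$ into $n_0$ progressions of step $n_0$ and apply Azuma's inequality to each. The probability is at most $n_0e^{-cn_0}\le r$.
\end{proof}

Two points \emph{interact} if they see a common variable. This implies $d(x,y)\le Cs(x)$.

\begin{lem}\label{inter}
Let $Y$ be a set of at most $n^{10}$ points. Suppose that
\begin{equation}\label{fresh}
x\notin Z\quad\text{and}\quad d(f^jx,Y)>r^{1/3}\ \text{ for }0\le j\le k_1.
\end{equation}
Then, for $X_0=x$ and outside an event of negligible probability, the points $X_0,\dots,X_n$ interact neither with each other nor with $Y$.
\end{lem}
\begin{proof}
By the definitions of $s$ and $\Lambda$, we have $s(X_{i+1})\le\Lambda s(X_i)$. Hence
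\begin{equation}\label{drift}
d(X_{i+k},f^kX_i)\le k\Lambda^ks(X_i).
\end{equation}
Fixing $h_j$ for $j>i$ and using (\ref{ball}) and Lemma~\ref{noise}(b), we get
\begin{equation}\label{spread}
\PP\big(X_{i+k}\in B(y,Rs(X_i))\mid X_0,\dots,X_i\big)\le CR^de^{-c_0k}\qquad(1\le k\le2k_3).
\end{equation}

First we exclude long stays in $Z$. Suppose that $X_i\notin Z$ and $X_{i+1},\dots,X_{i+k_3}\in Z$. By (\ref{drift}), each of the latter points is followed, within $k_1$ steps, by a point at distance at most $2\Lambda^{2k_1}\sigma$ from it. So $d(X_{i+k},fX_i)\le3k_3\Lambda^{2k_1}\sigma$ for some $k\in(k_3,k_3+k_1]$. By (\ref{spread}) this has negligible probability. We may thus assume that, up to time $2n$, the chain never spends $k_3$ consecutive steps in $Z$.

Suppose that $X_i$ and $X_{i+k}$ interact, with $1\le k\le k_1$. By (\ref{drift}), $\Delta(X_i)<\Lambda^{2k_1}s(X_i)$, which forces $s(X_i)=r$. Then $s<\sigma$ during the next $k_3$ steps, which we have excluded. For $k_1<k\le2k_3$, an interaction has negligible probability by (\ref{spread}).

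By (\ref{fresh}) and (\ref{drift}), no $X_j$ with $j\le k_1$ interacts with $Y$. For $j>k_1$, there is a time $i\ge0$ with $k_1\le j-i\le k_1+k_3$ and $s(X_i)=\sigma$. Apply (\ref{spread}) at each possible such time $i$, with $y\in Y$ or with $y=X_{i'}$, $i'<j-2k_3$. This covers all the remaining interactions.
\end{proof}

\begin{lem}\label{near}
In any $F$-graph, the points with $d(f^kx,x)\le r^{1/4}$ for some $1\le k\le k_2$ form a set of negligible measure. This set contains the points of $Z$ in the graph.
\end{lem}
\begin{proof}
Fix $k$. For such a point and $j\le k_3$, the iterate $f^jx$ is within $k_3\Lambda^{k_3}r^{1/4}$ of $f^{j\bmod k}x$. Cut the set into $C\Lambda^{dk_2}$ pieces of diameter at most $\rho_0\Lambda^{-k_2}/2$. The first $k_3$ iterates of each piece have diameter at most $\rho_0$. By Lemma~\ref{key} the total measure is at most $Ck_2\Lambda^{dk_2}e^{-c_0k_3}$.
\end{proof}

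\subsection{From the noise to a single diffeomorphism}

\begin{proof}[Proof of Proposition~\ref{typical}]
We now iterate $g_\omega=f\circ h_\omega$, with the same $\omega$ at every step. Note that $\|g_\omega\|_{C^2}\le r^{-2}$. Put $k=n^2$.

\emph{Coding the disks.} A \emph{code} is a sequence $y_0,\dots,y_k$ in a fixed maximal $e^{-k^2}$-separated subset of $M$. There are at most $e^{Cn^6}$ codes. Given a code and $t\in F_{y_k}$ with $|t|\le3\rho$, a \emph{sample orbit} is a $g_\omega$-orbit $w_0,\dots,w_k$ with $d(w_j,y_j)\le10\rho$ and
$$\exp_{y_0}^{-1}w_0\in F_{y_0},\qquad \exp_{y_k}^{-1}w_k\in t+E_{y_k}.$$
There is at most one. Indeed, the difference of two sample orbits stays in the cone around $F$, and at time $k$ it belongs to $E$. We write $w(t)=w_k$, and say that $t$ \emph{fails} if $S_n\phi(w(t))\ge\frac n2\int\phi\,dm$.

The code is \emph{valid} for $\omega$ if it is $e^{-k^2}$-close to an orbit $x,\dots,g_\omega^kx$ for which $k$ is a hyperbolic time. In this case we run the proof of Lemma~\ref{hyp} in the charts $\exp_{y_j}$, where the error $e^{-k^2}$ is far below $\Lambda^{-Ck}$. It shows that all sample orbits exist, that their endpoints form an $F$-graph, and that
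\begin{equation}\label{back}
d(w_{k-l},y_{k-l})\le Ce^{-\chi l}.
\end{equation}
Moreover, any disk of age $k$ centered at $g_\omega^kx$ is $O(e^{-\chi k})$-close to this graph. As $\Lambda^ne^{-\chi k}\to0$, each point of the disk with $S_n\phi\ge0$ has a failing coordinate $t$. So we must find $\omega$ for which the failing set is negligible for every valid code.

\emph{Sampling.} Fix a code and let $t_1,\dots,t_q$ be independent and uniform, with $q=n^7$. Let $Y_i$ consist of the points $w_0,\dots,w_{k-1}$ of the sample orbits of $t_1,\dots,t_i$, together with the points $g_\omega^jw(t_l)$ for $0\le j\le n$ and $l<i$. Call $t_i$ \emph{fresh} if these orbits exist and $x=w(t_i)$ satisfies (\ref{fresh}) with $Y=Y_i$. We claim that there is a negligible $p$ such that:
\begin{enumerate}
\item[(i)] for fixed $\omega$ making the code valid, and fixed $t_1,\dots,t_{i-1}$, the probability that $t_i$ is not fresh is at most $p$;
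\item[(ii)] for fixed $t_1,\dots,t_q$, the probability in $\omega$ that all of them are fresh and fail is at most $p^q$.
\end{enumerate}

For (i), the condition $x\notin Z$ is handled by Lemma~\ref{near}. Each point coming from an earlier sample excludes $k_1+1$ balls of radius $\Lambda^{k_1}r^{1/3}$. It remains to consider the case $d(f^jx,g_\omega^{-l}x)\le r^{1/3}$, with $j\le k_1$ and $1\le l\le k$. If $l\le k_2/2$, then $d(f^{j+l}x,x)\le r^{1/4}$ and Lemma~\ref{near} applies. If $l>k_2/2$, then by (\ref{back}) the point $x$ lies within the negligible distance $C\Lambda^{k_1}(e^{-\chi k_2/2}+r^{1/3})$ of $f^{-j}y_{k-l}$.

For (ii), let $S_i(\omega)$ be the set of variables seen by $Y_i$, when it exists. Suppose that $\omega'$ agrees with $\omega$ on $S_i(\omega)$. By the uniqueness of sample orbits, $\omega'$ gives the same orbits, the same $w(t_i)$ and the same $S_i$. Thus the event $\{S_i=S\}$ depends only on the variables in $S$. Conditionally on this event and on their values, the other variables are still independent and uniform. These data also determine whether $t_1,\dots,t_i$ are fresh and whether $t_1,\dots,t_{i-1}$ fail.

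Now reveal the forward orbit of $w(t_i)$ step by step. Until it interacts with itself or with $Y_i$, it has the law of the Markov chain. By Lemmas~\ref{mix} and \ref{inter}, a fresh $t_i$ fails with negligible conditional probability. This proves (ii).

\emph{Choosing $\omega$.} Let $\Omega$ be the event that the code is valid and that the failing $t$ have relative measure at least $4p$. By (i), for $\omega\in\Omega$ all the $t_i$ are fresh and fail with probability at least $(3p)^q$. By (ii) and Fubini's theorem, $\PP(\Omega)\le3^{-q}$. Since $3^{-n^7}e^{Cn^6}<1$, some $\omega$ avoids these events for all codes. Put $g_*=g_\omega$.

Finally, let $g_i\to g_*$ in $\diff^1(M)$. Any sequence of disks of age $k$ for $g_i$ has a subsequence converging uniformly to a disk of age $k$ for $g_*$. The condition $S_n\phi\ge0$ is closed, and the Lebesgue measure of compact sets of coordinates $t$ is upper semicontinuous. So the estimate persists near $g_*$, up to a constant factor. This gives (\ref{most}).
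\end{proof}

\section{A Poincar\'e inequality}\label{poincare}

It remains to prove Proposition~\ref{PI}. Let $N$ be a large integer, and put
$$T=N^3,\qquad Q=e^{N^5},\qquad \cD(f,s)=\|\psi\circ f-z\psi\|+[\psi]_s .$$
Here $\psi$ has mean zero, $|z|=1$, $s\le1/Q$, and $f\in\cU$ is conservative. The perturbations will not depend on $\psi$ or $z$, and the constants will not depend on $N$ or $s$ either. We denote by
$$Z(f,s)=\{x: d(f^kx,x)\le s/2\text{ for some }1\le k\le T\}$$
the set of nearly periodic points, and by $Z^+(f,s)$ its $s$-neighborhood.

In general, passing from $[\psi]_{s/Q}$ to $[\psi]_s$ costs a factor of order $Q$. In \ref{scales} we reduce this factor to $Q^{o(1)}$ by a perturbation, apart from an error supported near $Z(f,s)$. In \ref{small} we show that this error is harmless if $Z(f,s)$ is very small, and in \ref{conclusion} we make it so.

\subsection{Passing to a larger scale}\label{scales}

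The perturbation is supported in the base of a tower, which is built in the Appendix.

\begin{lem}\label{tower}
There is an open set $V$, whose components have diameter at most $s$, such that $V\cap f^jV=\emptyset$ for $1\le j\le N$. Moreover, for each $x\notin Z(f,s)$, the inclusion $B(f^jx,se^{-N^4})\subset V$ holds for some $j\in[1,T]$ and for some $j\in[-T,-1]$.
\end{lem}

We also need a field whose support is thin along every line, but which takes prescribed values on every line. Let $\Sigma\subset\mathbb R^d$ be the union of the spheres of radius $d$ centered on $\mathbb Z^d$. The components of its complement have diameter at most $2d$.

\begin{lem}\label{model}
Given vectors $v_1,\dots,v_q$ of norm at most $1$, there is a smooth divergence free field $X$ on $\mathbb R^d$, vanishing near $\Sigma$, with $\|X\|_{C^2}\le Cq^3$, such that on every segment of length $3d$:
\begin{itemize}
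\item the support of $X$ occupies a proportion at most $1/10$;
\item for each $k$, a proportion at least $c/q$ of the points $y$ have $X\equiv v_k$ on $B(y,c/q)$.
\end{itemize}
\end{lem}
\begin{proof}
Let $\vartheta\ge0$ be smooth, $\mathbb Z^d$-periodic, and vanish exactly on $\Sigma$. Each segment meets $\Sigma$ in a finite non-empty set. By compactness there is $\eta>0$ such that $\{\vartheta\le\eta\}$ occupies at most a tenth of each segment. In particular $\vartheta$ takes all values of $[0,\eta]$ on it.

Choose bump functions $\zeta_1,\dots,\zeta_q$ with disjoint supports in $(0,\eta)$, each equal to $1$ on an interval of length $\eta/(3q)$, with $j$-th derivatives $O(q^j)$. On each component of $\mathbb R^d\setminus\Sigma$, let $\beta_k$ be a uniformly bounded affine $(d-2)$-form with $d\beta_k=i_{v_k}\mathrm{vol}$. Define $X$ by $i_X\mathrm{vol}=\sum_kd(\zeta_k(\vartheta)\beta_k)$.
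\end{proof}

\begin{pro}\label{stage}
Let $f$ be smooth with $\|f\|_{C^2}\le1/s$. There is a smooth conservative $H$, within $N^{-10}$ of the identity in $C^1$ and within $se^{-N^4}$ in $C^0$, with $\|H\|_{C^2}\le e^{-cN}Q/s$, such that
$$\cD(f,s)\le e^{CN^4\log N}\Big(\cD(f\circ H,s/Q)+\|\psi1_{Z^+(f,s)}\|\Big).$$
\end{pro}
\begin{proof}
Write $Z,Z^+$ for $Z(f,s),Z^+(f,s)$. Put $\mu=e^{c_0N/(2d)}$. The map $f^j$ preserves volume and expands $u$-volume in the cone around $F$. So for $j\ge N$, each of $Df^j$ and $Df^{-j}$ contracts some direction by at least $\mu$, at every point.

Let $\ell_i=\mu^is/Q$, and let $L$ be the largest index with $\ell_L\le se^{-2N^4}$. Then $L\le CN^4$. Put
$$V(t)=\Big\{x: d(x,M\setminus V)>\frac{t\,se^{-N^4}}{L+2}\Big\}.$$
Each $x\notin Z$ visits $V(L+1)$ within $T$ steps, both forward and backward. The margin between $V(t)$ and the complement of $V(t-1/4)$ is much larger than $N\Lambda^T\ell_L$.

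Choose a chart of our atlas for each component of $V$. Apply Lemma~\ref{model} to the vectors $\pm2^{-j}e_1,\dots,\pm2^{-j}e_d$ with $0\le j\le\log_2\mu$, so that $q\le CN$. For $1\le i\le L$, consider the field $\ell_iX(\cdot/\ell_i)$. Keep it only on those components of the complement of $\ell_i\Sigma$ which meet the $N\ell_i$-neighborhood of $V(i)$. Let $h_i$ be its time-$\tau$ map, with $\tau=N^{-20}$.

Then $h_i$ is supported in $V(i-1/4)$, it is $CN^{-17}$-close to the identity in $C^1$, and $\|D^2h_i\|\le1/\ell_i$. So $H=h_L\circ\dots\circ h_1$ has the stated size. Define
$$\cD_i=\|\psi\circ f\circ h_L\circ\dots\circ h_{i+1}-z\psi\|+[\psi]_{\ell_i,V(i)}+\|\psi1_{Z^+}\| .$$
We will show that
\begin{equation}\label{level}
\cD_i\le N^C\cD_{i-1}\qquad(1\le i\le L).
\end{equation}
Write $\ell=\ell_i$, $h=h_i$, $G=h_L\circ\dots\circ h_{i+1}$, $g=f\circ G\circ h$ and $\tilde\psi=\psi\circ h^{-1}$. Cover the $2N\ell$-neighborhood of $V(i)$ by balls $B_0$ of radius $\ell$, with $\ell$-separated centers. Let $B$ be the ball $B_0$ enlarged by a big fixed factor.

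\emph{Step 1: two controlled directions.} We find unit vectors $v^-,v^+$ for each $B$ such that, for all $|t|\le3d\ell$,
\begin{equation}\label{two}
\sum_B\int_B|\psi(y+tv^-)-\psi(y)|^2+|\tilde\psi(y+tv^+)-\tilde\psi(y)|^2\,dy\le N^C\cD_{i-1}^2 .
\end{equation}
The balls centered in $Z$ contribute at most $C\|\psi1_{Z^+}\|^2$, for any choice of vectors. So let $B$ have center $x\notin Z$.

Let $j\ge1$ be minimal with $f^{-j}x\in V(i-1/2)$. Then $N<j\le T$. The intermediate iterates avoid the supports of $h$ and $G$, so $g^{-j}=(Gh)^{-1}f^{-j}$ on $2B$. Choose $v^-$ contracted by $Df^{-j}(x)$. By Taylor's formula, for $y\in B$,
$$d\big(g^{-j}(y+tv^-),g^{-j}y\big)\le C\ell/\mu+e^{CT}\ell^2/s\le C\ell_{i-1},$$
and these points lie in $V(i-3/4)$. Thus $g^{-j}$ conjugates the translation to a map as in Lemma~\ref{osc}(a), at scale $\ell_{i-1}$. Divide the balls into $CT$ families, each with one value of $j$ and with disjoint doubles. Apply the lemma to each family, and use $\|\psi\circ g^j-z^j\psi\|\le T\cD_{i-1}$. This bounds the first term of (\ref{two}).

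For the second term, let $j\ge1$ be minimal with $f^jx\in V(i-1/2)$. Now $g^jh^{-1}=f^jG$ on $2B$. Choose $v^+$ so that $w=DG(x)v^+$ is contracted by $Df^j(Gx)$, and put $\Phi_t(y)=G^{-1}(Gy+tw)$. This map preserves volume, and the preceding argument bounds $\tilde\psi\circ\Phi_t-\tilde\psi$. Moreover,
$$|\Phi_t(y)-(y+tv^+)|\le C\ell^2\|D^2G\|\le C\ell^2/\ell_{i+1}=C\ell_{i-1}.$$
Since $h^{-1}$ is $2$-Lipschitz, Lemma~\ref{osc}(a) lets us replace $\Phi_t$ by the translation. This proves (\ref{two}).

\emph{Step 2: removing $h$.} Outside the support of $h$ we have $\tilde\psi=\psi$. For $y\in B_0$ and $t,t'$ uniform in $[0,3d\ell]$, put
$$y_1=y+tv^+,\qquad y_2=y_1+t'v^-,\qquad y_3=y+t'v^- .$$
By Lemma~\ref{model}, with probability at least $7/10$ all three points avoid the support. In that case
\begin{multline*}
\tilde\psi(y)-\psi(y)=\big(\tilde\psi(y)-\tilde\psi(y_1)\big)+\big(\psi(y_1)-\psi(y_2)\big)\\
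+\big(\tilde\psi(y_2)-\tilde\psi(y_3)\big)+\big(\psi(y_3)-\psi(y)\big).
\end{multline*}
Square this, integrate in $y,t,t'$ and use (\ref{two}). We obtain
\begin{equation}\label{remove}
\|\psi\circ h-\psi\|=\|\tilde\psi-\psi\|\le N^C\cD_{i-1}.
\end{equation}
As $\|\psi\circ f\circ G-z\psi\|=\|\psi\circ g-z\psi\circ h\|$, this bounds the first term of $\cD_i$.

\emph{Step 3: all translations.} Let $y\in B_0$ be within $O(\ell)$ of $V(i)$, and let $v=\tau\ell v_k$. For a proportion at least $c/q$ of the $t\in[0,3d\ell]$, the point $y'=y+tv^-$ satisfies $h(y')=y'+v$. For these $t$,
$$\psi(y+v)-\psi(y)=\big(\psi(y+v)-\psi(y'+v)\big)+\big(\psi(hy')-\psi(y')\big)+\big(\psi(y')-\psi(y)\big).$$
By (\ref{two}) and (\ref{remove}), the $L^2$ norm of $\psi(\cdot+v)-\psi$ on the set of these $y$ is at most $N^C\cD_{i-1}$. By binary expansion, any vector of length $O(\ell)$ is a sum of at most $N^C$ vectors $\tau\ell v_k$, with partial sums $O(\ell)$, plus an error $O(\ell_{i-1})$. The error is handled by Lemma~\ref{osc}(a). Hence $[\psi]_{\ell,V(i)}\le N^C\cD_{i-1}$, and (\ref{level}) is proved.

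To finish, let $\ell'=\Lambda^{-T}\ell_L$ and $d(x,y)<\ell'$. Either both points lie in $Z^+$, or for some $j\le T$ we have $f^jx\in V(L)$ and $d(f^jx,f^jy)<\ell_L$. So $[\psi]_{\ell'}\le e^{CT}\cD_L$. Since $s/\ell'\le e^{3N^4}$, Lemma~\ref{osc}(a) gives
$$\cD(f,s)\le e^{CN^4}\cD_L\le e^{CN^4}N^{CL}\cD_0,$$
which is the required bound.
\end{proof}

\subsection{Small sets}\label{small}

\begin{lem}\label{hardy}
There is $c>0$ such that, if $2\le R\le s^{-c}$ and $Y$ is covered by $R$ balls of radius $Rs$, then $\|\psi1_Y\|\le C\log R\cdot\cD(f,s)$.
\end{lem}
\begin{proof}
Partition $M$ into cells of diameter at most $s$ and volume at least $s^d/C$, and denote averaging on cells by a bar. Then $\|\psi-\bar\psi\|\le C[\psi]_s$. Put $w=\overline{1_{f^{-k}Y}}$. By (\ref{ball}) we can choose $k\le C\log R$ with $w\le R^{-2(d+1)}$. Also $\int w\,dm\le CR^{d+1}s^d$. As $d\ge3$,
$$\|w\|_{L^{d/2}}\le\|w\|_\infty^{1-2/d}\|w\|_{L^1}^{2/d}\le Cs^2 .$$
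By Jensen's inequality,
$$\|\psi1_Y\|=\|(\psi\circ f^k)1_{f^{-k}Y}\|\le k\|\psi\circ f-z\psi\|+C[\psi]_s+\Big(\int|\psi|^2w\,dm\Big)^{1/2}.$$
The last term is at most $C[\psi]_s$, by Lemma~\ref{osc}(b) and H\"older's inequality.
\end{proof}

\subsection{Nearly periodic points}\label{conclusion}

\begin{proof}[Proof of Proposition~\ref{PI}]
Put $s_j=Q^{-j}$, $J=N^5$ and $f_1=f'$. We construct $f_2,\dots,f_J$ with $\|f_j\|_{C^2}\le1/s_j$. Given $f_j$, let $H_j$ come from Proposition~\ref{stage} at scale $s_j$, and set
$$f_{j+1}=f_j\circ H_j\circ h .$$
Here $h$ is a realization, to be chosen, of the random map of Lemma~\ref{noise} with constant size $s_je^{-N^4}$ and strength $N^{-10}$. We keep only the indices $\alpha$ for which $B(x_\alpha,s_\alpha)$ meets $Z(f_j,s_j)$. So $h$ is supported in $Z^+(f_j,s_j)$, and the density bound of Lemma~\ref{noise}(b) holds at the points of $Z(f_j,s_j)$. The $C^2$ bound for $f_{j+1}$ follows from the chain rule. All the $f_j$ tend to $f'$ in $C^1$ as $N\to\infty$, because $JN^{-10}\to0$.

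For $1\le k\le T$ let $Z_j^k=\{x:d(f_j^kx,x)\le s_j\}$. We claim that, with $\theta=Q^{-d}e^{2dN^4}$,
\begin{equation}\label{periods}
\EE\,m(Z^k_{j+1})\le\theta\,m(Z_j^k)+\sum_{l<k}m(Z_j^l).
\end{equation}
The first $T$ iterates of $f_j$ and $f_{j+1}$ differ by much less than $s_j/4$. So only points $x\in Z_j^k\cap Z(f_j,s_j)$ can belong to $Z_{j+1}^k$. Suppose that such an $x$ lies in no $Z_j^l$ with $l<k$. Then its iterates at times $1,\dots,k-1$ stay at distance at least $s_j/2$ from $x$, and see none of its variables. Fix all the other variables. The point $f_{j+1}^kx$ is then the image of $h(x)$ by a fixed conservative map. By Lemma~\ref{noise}(b), it falls in $B(x,s_{j+1})$ with probability at most $C(N^{10}e^{N^4}/Q)^d\le\theta$. This proves (\ref{periods}).

Let $W_j=\sum_k\theta^km(Z_j^k)$. By (\ref{periods}), $\EE W_{j+1}\le3\theta W_j$, and we choose $h$ so that $W_{j+1}\le3\theta W_j$. As $W_1\le1$, for $j\ge N^4$ we get
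$$m\Big(\bigcup_kZ_j^k\Big)\le\theta^{-T}(3\theta)^{j-1}\le s_j^{\,d-C/N}.$$
This union contains the ball of radius $s_j\Lambda^{-T}/4$ around each point of $Z(f_j,s_j)$. So $Y=Z^+(f_j,s_j)$ is covered by $s_j^{-C/N}$ balls of radius $2s_j$. Lemma~\ref{hardy} applies at scale $s_{j+1}$ and gives
$$\|\psi1_Y\|\le CN^{10}\,\cD(f_{j+1},s_{j+1}).$$
Since $h$ is supported in $Y$, we have
$$\cD(f_j\circ H_j,s_{j+1})\le\cD(f_{j+1},s_{j+1})+2\|\psi1_Y\|.$$
Proposition~\ref{stage} now yields
$$\cD(f_j,s_j)\le Q^{C\log N/N}\,\cD(f_{j+1},s_{j+1})\qquad(N^4\le j<J).$$
Apply Lemma~\ref{osc}(b) at scale $s_{N^4}$, and then these inequalities. With $f=f_J$ and $r=s_J$ we obtain
$$\|\psi\|\le r^{-C\log N/N}\,\cD(f,r).$$
For large $N$ the exponent is less than $\kappa$.
\end{proof}

\section{Appendix: Towers with margins}

We prove Lemma~\ref{tower}. It is a quantitative form of the topological towers of \cite{BC}. General position is obtained from the local lemma \cite{EL}: finitely many events, each of probability at most $p$ and independent of the family of all but $D$ others, can be avoided simultaneously if $4pD\le1$. The base is selected by the rule on binary digits of \cite{AGLP}.

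\begin{proof}[Proof of Lemma~\ref{tower}]
Put $Z=Z(f,s)$, $\delta=s\Lambda^{-2T}$ and $\gamma=e^{-N^4/2}$. Take a maximal $\delta$-separated set $\{x_\alpha\}$. Let $B_\alpha$ be the ball centered at $x_\alpha$ with a radius chosen independently and uniformly in $[\delta,2\delta]$. If $x\notin Z$, the points $fx,\dots,f^Tx$ are more than $6\delta$ apart, and so are $f^{-1}x,\dots,f^{-T}x$.

Take a maximal $\gamma\delta$-separated subset of $M\setminus Z$. For each of its points and each direction of time, consider the event that more than $d$ of these $T$ iterates lie within $2\Lambda^T\gamma\delta$ of $\bigcup\partial B_\alpha$. Different iterates involve different radii, so its probability is at most $e^{CT}\gamma^{d+1}$. It shares radii with at most $e^{CT}\gamma^{-d}$ other events. By the local lemma we can fix radii for which no such event occurs. Then, for every $x\notin Z$, each of the two orbit segments contains $T/(d+2)$ consecutive points at distance more than $\Lambda^T\gamma\delta$ from all the spheres.

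Order the indices and partition $M$ into the cells $B_\alpha\setminus\bigcup_{\alpha'<\alpha}B_{\alpha'}$. Call two distinct cells adjacent if the image of one by some $f^j$, $|j|\le N$, meets the other. Each cell has at most $e^{CN}$ neighbors. So we can label the cells by binary words of length $p\le CN$, with different labels on adjacent cells.

Let $V_0$ be the set of $y$ such that no $f^jy$ with $0<|j|\le N$ lies in the cell of $y$. For $1\le i\le p$, obtain $V_i$ from $V_{i-1}$ by deleting each point $y$ with $i$-th digit $0$ for which some $f^jy$, $|j|\le N$, is a point of $V_{i-1}$ with $i$-th digit $1$. Two points of $V_p$ at most $N$ steps apart on an orbit would lie in adjacent cells with the same label. Hence $V_p\cap f^jV_p=\emptyset$ for $1\le j\le N$.

Every point of $V_0$ is within $pN$ steps of $V_p$. Whether $y$ belongs to $V_p$ depends only on the cells of $f^jy$ for $|j|\le(p+1)N$. The middle point of each stretch of $T/(d+2)$ points found above belongs to $V_0$, and $T$ is much larger than $pN$. So near the middle of the stretch there is a point $y$ with $B(y,\gamma\delta)\subset V_p$. Since $\gamma\delta\ge se^{-N^4}$, we can take for $V$ the interior of $V_p$ with the spheres removed.
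\end{proof}

\end{document}
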